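\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\Av}{Av}

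\title{On the Batchelor scale conjecture for arbitrary smooth stirring with weak transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Batchelor scale conjecture predicts that stirring cannot drive the length scale of a scalar with diffusivity $\kappa$ below the order $\sqrt\kappa$. Equivalently, the exponential decay rate of the scalar should stay bounded as $\kappa\to0$. We prove this for every smooth stirring of the torus, feedback strategies included, once the velocity is perturbed by a Kraichnan noise. The amplitude of the noise may be as small as any fixed power of $\kappa$, but it cannot be zero. As a special case, we establish the conjecture for the Kraichnan model in the Batchelor regime, in every dimension. The proof rests on cancellation estimates for Lie derivatives in negative Sobolev norms that depend on $\kappa$.
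\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A mean-zero scalar $\theta$, such as a temperature or a dye concentration, which is carried by an incompressible flow and has diffusivity $\kappa$, loses variance according to
\begin{equation}\label{eq:length}
\frac{\mathrm d}{\mathrm dt}\log\norm{\theta_t}_{L^2}=-\kappa\,\ell_t^{-2},
\qquad \ell_t:=\frac{\norm{\theta_t}_{L^2}}{\norm{\nabla\theta_t}_{L^2}} .
\end{equation}
Stirring shortens the filamentation length $\ell_t$ and so speeds up the decay. Batchelor \cite{Bat} argued that the shortening stops at the scale $\sqrt{\kappa/\Gamma}$, where $\Gamma$ is the rate of strain. Miles and Doering \cite{MD} found numerically that this scale is not beaten even when the velocity is chosen at each instant to mix as fast as possible. The \emph{Batchelor scale conjecture} asks for a proof that $\ell_t^{-2}\lesssim\kappa^{-1}$ on average in time. By \eqref{eq:length}, this means that the exponential decay rate of $\theta$ is bounded uniformly in $\kappa$.

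The opposite inequality, that the rate stays away from zero, is known for the stochastic Navier--Stokes equations \cite{BBP} and for many white-in-time flows \cite{GY,CDG,Row1,LTZ}. Much less is known in the direction of the conjecture. For a general Lipschitz velocity, the norm of $\theta$ is only known to be bounded below by a double exponential \cite{Poon,MD}. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY}, building on \cite{HR}, bounded the rate by $C\kappa^{-q}$, $q>3$, for the two-dimensional stochastic Navier--Stokes equations. The first uniform bound was obtained by Chemnitz and Chemnitz \cite{CC}, for a white-in-time flow with four modes and a three-dimensional analogue. Stacy \cite{Sta} extended it to every finite set of white-in-time Fourier modes on $\T^2$, with a constant depending on that set. Two difficulties remain beyond these works:

\begin{itemize}[leftmargin=*]
\item The arguments of \cite{CC,Sta} project onto finitely many modes, chosen so that a term in It\^o's formula has a sign. They do not cover a noise with infinitely many modes, such as the power-law model of Kraichnan \cite{Kra}. Nor do they allow a drift, or a noise that is not statistically homogeneous.
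\item The conjecture cannot hold for every smooth velocity. Rowan \cite{Row2} constructed a divergence-free field in $L^\infty_tC^\infty_x$ on $\T^4$ and a solution that decays faster than every exponential.
\end{itemize}

In this paper we prove the conjecture for the Kraichnan model in the Batchelor regime, and we show that an extremely weak noise of this type enforces it for \emph{every} smooth stirring. Our main tool is the cancellation found by Alonso-Or\'an and Bethencourt de Le\'on \cite{AB} in their study of the stochastic Boussinesq equations, which generalises an estimate of Crisan, Flandoli and Holm \cite{CFH}. It says that, for a first order operator $\cQ$ and a pseudodifferential operator $\cP$, the expression
\begin{equation}\label{eq:AB}
\ip{\cP\cQ^2f}{\cP f}+\norm{\cP\cQ f}_{L^2}^2
\end{equation}
has only the order of $\norm{\cP f}_{L^2}^2$. In \cite{AB} the operator $\cP$ has positive order, and the estimate keeps Sobolev norms from growing. Here $\cP$ has negative order, and the estimate keeps them from collapsing.

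\subsection*{Main results.} On $\T^d=\mathbb R^d/(2\pi\Z)^d$, $d\ge2$, we study
\begin{equation}\label{eq:main}
\mathrm d\theta+\Lie_u\theta\dd t+\sum_{i}\Lie_{\xi_i}\theta\circ\mathrm dB^i_t
+\eps\sum_{n}\Lie_{\sigma_n}\theta\circ\mathrm dW^n_t=\kappa\Delta\theta\dd t ,
\end{equation}
where $\Lie_v=v\cdot\nabla$ and all vector fields are divergence-free. The stirring consists of an adapted velocity $u$, which may depend on the past of the noise and of $\theta$, and of arbitrary smooth fields $\xi_i$. Either may vanish. The fields $\sigma_n$ form a Kraichnan noise, whose Fourier amplitudes satisfy
\begin{equation}\label{eq:spectrum}
c_*|k|^{-\beta}\le a_k=a_{-k}\le c_*^{-1}|k|^{-\beta},\qquad \beta>\tfrac d2+1 .
\end{equation}
This range of $\beta$ is the Batchelor regime, in which the noise is differentiable in space. The datum $\theta_0\in L^2$ is deterministic, nonzero and of mean zero. We write
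\[
|f|_r=\sum_{k\in\Z^d}(1+|k|^2)^{r/2}|\hat f(k)|,\qquad
\Av(g)=\limsup_{T\to\infty}\frac1T\int_0^Tg_t\dd t .
\]

\begin{theorem}\label{th:uniform}
Let $s>\beta+1$. There is $C=C(d,\beta,c_*,s)$ with the following property. Suppose that $0\le\kappa\le1$, $0<\eps\le1$ and $\eps^2\ge\kappa^{s-\beta}$, and put
\[
\mathcal S=1+\sum_i|\xi_i|_{s+2}^2+\Av(|u|_{s+2}).
\]
Then every solution of \eqref{eq:main} satisfies, almost surely,
\begin{equation}\label{eq:rates}
\liminf_{t\to\infty}\frac1t\log\norm{\theta_t}_{H^{-\beta}}\ge-C\mathcal S,
\qquad
\limsup_{t\to\infty}\frac1t\log\sum_{|j|=1}|\hat\theta_t(j)|\ge-C\mathcal S .
\end{equation}
If $\kappa>0$, then also $\Av(\ell^{-2})\le C\mathcal S/\kappa$ almost surely.
\end{theorem}

When the noise vanishes with $\kappa$, only the rate of strain survives in the bound, as Batchelor predicted.

\begin{theorem}\label{th:strain}
Let $\nu>0$, $s=\beta+2\nu+2$, $\eps=\kappa^\nu$ and $\xi_i=0$. There is $C=C(d,\beta,c_*,\nu)$ such that, for all $\Gamma,\Gamma'>0$, one can find $\kappa_0>0$ with the following property. If $0<\kappa\le\kappa_0$ and, almost surely,
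\[
\Av(\norm{\nabla u}_{L^\infty})\le\Gamma,\qquad \Av(|u|_{s+2})\le\Gamma',
\]
then every solution of \eqref{eq:main} satisfies $\Av(\ell^{-2})\le C\,\Gamma/\kappa$ almost surely.
\end{theorem}

For the Kraichnan model itself, the bound is attained.

\begin{theorem}\label{th:kraichnan}
Let $u=0$, $\xi_i=0$ and $\eps=1$. There are $c,C>0$, depending only on $d,\beta,c_*$, such that for every $\kappa\in(0,1]$ and every datum, almost surely,
\[
\frac c\kappa\le\liminf_{T\to\infty}\frac1T\int_0^T\ell_t^{-2}\dd t
\le\limsup_{T\to\infty}\frac1T\int_0^T\ell_t^{-2}\dd t\le\frac C\kappa .
\]
\end{theorem}

\begin{remark}
The new part of Theorem \ref{th:kraichnan} is the last inequality. The first is of the type proved in \cite{GY,CDG,Row1,LTZ}, and we include a proof for completeness. By the example in \cite{Row2}, Theorem \ref{th:uniform} does not extend to $\eps=0$. For $\kappa=0$, the second bound in \eqref{eq:rates} shows that the mixing rate in $H^{-r}$ stays bounded as $r\to\infty$. This answers, for the flows considered here, a question raised in \cite[Section 1.2]{CC}.
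\end{remark}

The mechanism behind the proof is as follows. By the cancellation in \eqref{eq:AB}, smooth stirring changes a negative Sobolev norm at a bounded rate. Such a norm can therefore collapse only through diffusion at frequencies above $\kappa^{-1/2}$. Before it is dissipated, however, the scalar at those frequencies feeds the low modes through the noise. This effect is the \emph{high-frequency stochastic instability} of \cite{HR,HPRY}. We measure what it will deliver by a second, $\kappa$-dependent norm, and apply It\^o's formula to the logarithm of the sum of the two. Logarithms of norms are used in a similar way in \cite{CFH,AB,CC,Sta}. In our case the drift of the logarithm is not bounded below, and the new step is a bounded correction that repairs this.

\subsection*{Plan of the paper.}
\begin{itemize}[leftmargin=*]
\item Section \ref{sec:model} describes the noise and gives the It\^o form of the equation.
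\item Section \ref{sec:prelim} introduces the weights, records the cancellation estimates, and states a quantitative lower bound valid for all times.
\item Section \ref{sec:proofs} proves that bound, and then treats the lowest Fourier modes.
\item Section \ref{sec:batchelor} deduces Theorems \ref{th:uniform}, \ref{th:strain} and \ref{th:kraichnan}.
\item Section \ref{sec:conclusions} discusses the scope of the results and some further questions.
\item Appendix \ref{sec:appendix} contains the proofs of the cancellation estimates.
\end{itemize}

\section{The stochastic advection--diffusion equation}\label{sec:model}

\subsection{The Kraichnan noise}
We give $\T^d$ its normalised measure and set $e_m(x)=e^{\ii m\cdot x}$. For $k\in\Z^d\setminus\{0\}$, let $\Pi_k$ be the orthogonal projection onto $k^\perp$. Choose one vector from each pair $\pm k$, and an orthonormal basis $\mathbf b_{k,1},\dots,\mathbf b_{k,d-1}$ of $k^\perp$. The sequence $(\sigma_n)$ enumerates the fields
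\[
\sqrt2\,a_k\mathbf b_{k,l}\cos(k\cdot x),\qquad \sqrt2\,a_k\mathbf b_{k,l}\sin(k\cdot x).
\]
Sums that involve $a_k$ always run over all $k\ne0$. By \eqref{eq:spectrum}, $\sum_ka_k^2|k|^2<\infty$. Adding the contributions of the sine and the cosine gives, for every $F\in L^1(\T^d;\mathbb C^d)$,
\begin{equation}\label{eq:parseval}
\sum_n\Big|\int\sigma_n\cdot F\Big|^2=\sum_ka_k^2|\Pi_k\hat F(k)|^2 .
\end{equation}
Take $F=\ii j f e_{-j}$ in \eqref{eq:parseval}, and note that $\sigma_n\cdot\nabla\sigma_n=0$ and $\sum_n\sigma_n\otimes\sigma_n=\sum_ka_k^2\Pi_k$. This gives
\begin{equation}\label{eq:fourier}
\sum_n|\widehat{\Lie_{\sigma_n}f}(j)|^2=\sum_ka_k^2|\Pi_kj|^2|\hat f(j+k)|^2,
\qquad
\sum_n\widehat{\Lie^2_{\sigma_n}f}(j)=-\sum_ka_k^2|\Pi_kj|^2\hat f(j).
\end{equation}

\subsection{The It\^o form}
Let $B^i$, $W^n$ be independent Brownian motions with respect to a filtration satisfying the usual conditions. We understand \eqref{eq:main} as
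\begin{equation}\label{eq:ito}
\begin{split}
\mathrm d\theta={}&\Big(\kappa\Delta-\Lie_u+\frac12\sum_i\Lie_{\xi_i}^2+\frac{\eps^2}2\sum_n\Lie_{\sigma_n}^2\Big)\theta\dd t\\
&-\sum_i\Lie_{\xi_i}\theta\dd B^i_t-\eps\sum_n\Lie_{\sigma_n}\theta\dd W^n_t .
\end{split}
\end{equation}

\section{Preliminaries, notation and main results}\label{sec:prelim}

\subsection{Preliminaries and notation}

\subsubsection{Assumptions on the stirring.}
Fix $s>\beta+1$, $\kappa\in[0,1]$ and $\eps\in(0,1]$. The fields $\xi_i$ are deterministic, independent of time and divergence-free, with $\sum_i|\xi_i|_{s+2}^2<\infty$. The field $u$ is progressively measurable and divergence-free, and $t\mapsto|u_t|_{s+2}$ is almost surely locally bounded. We write $\jb m=(1+|m|^2)^{1/2}$ and $\norm f_{H^r}^2=\sum_m\jb m^{2r}|\hat f(m)|^2$. For $r\ge0$ we have $\norm f_{H^r}\le|f|_r$ and $|fg|_r\le C_r|f|_r|g|_r$.

\subsubsection{Weights.}
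For $h\in(0,1]$, let $\mathcal W_h$ be the class of functions on $\mathbb R^d$ of the form
\[
w(\eta)=c\,(1+\lambda_1|\eta|^2)^{-s_1}(1+\lambda_2|\eta|^2)^{-s_2},
\]
where $c>0$, $0<\lambda_1\le h^2$, $0\le\lambda_2\le h^2$, $s_1\ge\beta$, $s_2\ge0$ and $s_1+s_2\le s$. Given $w\in\mathcal W_h$, let $\cP$ be the Fourier multiplier with symbol $\sqrt w$. Since $\beta>2$, it maps $H^{-2}$ compactly into $L^2$. For a real mean-zero $f\in L^2$ we put
\[
E_w(f)=\norm{\cP f}_{L^2}^2,\qquad
E_w'(f)=\norm{\nabla\cP f}_{L^2}^2,\qquad
I_w(f)=\sum_{m\ne0}q_w(m)|\hat f(m)|^2,
\]
where
\begin{equation}\label{eq:q}
q_w(m)=\sum_{k:\ |m+k|\le|m|/2}a_k^2\,|\Pi_km|^2\,w(m+k).
\end{equation}
Thus $I_w$ measures the transfer from each frequency to frequencies at most half as large. In \eqref{eq:q} we have $|k|\ge|m|/2$ and $|\Pi_km|=|\Pi_k(m+k)|\le|m+k|$. Hence
\begin{equation}\label{eq:qupper}
q_w(m)\le C|m|^{-2\beta}\sum_{j\in\Z^d}|j|^2w(j).
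\end{equation}

\subsubsection{Cancellation estimates.}
The next proposition is proved in Appendix \ref{sec:appendix}.

\begin{proposition}\label{prop:cancel}
Let $w\in\mathcal W_h$, and let $f\in L^2$ be real with mean zero. If $\xi$ is divergence-free and $|\xi|_{s+2}<\infty$, then
\begin{align}
|\ip{\cP\Lie_\xi f}{\cP f}|&\le C\big(\norm{\nabla\xi}_{L^\infty}+h|\xi|_{s+2}\big)E_w(f),\label{eq:c1}\\
\big|\ip{\cP\Lie^2_\xi f}{\cP f}+\norm{\cP\Lie_\xi f}_{L^2}^2\big|&\le C|\xi|_{s+2}^2E_w(f).\label{eq:c2}
\end{align}
For the Kraichnan fields,
\begin{align}
\Big|\sum_n\Big(\ip{\cP\Lie^2_{\sigma_n}f}{\cP f}+\norm{\cP\Lie_{\sigma_n}f}_{L^2}^2\Big)-I_w(f)\Big|&\le CE_w(f),\label{eq:c3}\\
\sum_n\ip{\cP\Lie_{\sigma_n}f}{\cP f}^2&\le2I_w(f)E_w(f)+CE_w(f)^2.\label{eq:c4}
\end{align}
The constant $C$ is independent of $h$ and $w$.
\end{proposition}

\begin{remark}
Estimate \eqref{eq:c2} is the cancellation of \cite{AB}, in a form that is uniform over $\mathcal W_h$. The Kraichnan fields are too rough for \eqref{eq:c2} to be summed over $n$. What fails to cancel is the nonnegative term $I_w$, and this term drives the proof.
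\end{remark}

\subsubsection{Two facts on martingales.}
We use two standard results, see \cite{RY}. A nonnegative continuous local supermartingale $U$ with deterministic $U_0>0$ satisfies $\mathbb P(\sup_tU_t\ge\lambda U_0)\le1/\lambda$. A continuous local martingale $M$ satisfies $|M_t|=O(1+[M]_t)$ almost surely as $t\to\infty$.

\subsection{Statement of the main results}

\begin{definition}[Solution]
A solution of \eqref{eq:main} is an adapted real process $\theta$, with weakly continuous paths in $L^2$, which satisfies \eqref{eq:ito} when tested against smooth functions. If $\kappa>0$, we also require its paths to lie in $L^2_{\rm loc}([0,\infty);H^1)$.
\end{definition}

For $\kappa>0$ and a prescribed $u$, a unique solution exists by the variational theory \cite[Chapter 4]{LR} and localisation. All our estimates are a priori, so they apply equally when $u$ is determined by $\theta$. The mean of a solution stays zero. For $\kappa>0$, It\^o's formula for the squared norm \cite[Theorem 4.2.5]{LR} and the antisymmetry of the Lie derivatives give
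\begin{equation}\label{eq:energy}
\norm{\theta_t}_{L^2}^2=\norm{\theta_0}_{L^2}^2-2\kappa\int_0^t\norm{\nabla\theta_r}_{L^2}^2\dd r .
\end{equation}

The following estimate is the core of the paper. It requires no relation between $\eps$ and $\kappa$, whose relative size enters through
\[
\Theta=\big(\kappa^{s-\beta}\eps^{-2}\big)^{1/(s-\beta-1)} .
\]

\begin{theorem}\label{th:general}
There are $C,p>0$ depending only on $d,\beta,c_*,s$, and for each $h\in(0,1]$ a constant $C_h\ge1$ depending also on $h$, such that the following holds. Put
\begin{equation}\label{eq:N}
N_t=\norm{\nabla u_t}_{L^\infty}+h(1+|u_t|_{s+2})+\sum_i|\xi_i|_{s+2}^2+C_h(\kappa+\eps^2+\Theta).
\end{equation}
Then for every solution and every $\delta\in(0,1)$, with probability at least $1-\delta^{p}$,
\[
\norm{\theta_t}_{H^{-\beta}}\ge\frac{\delta}{C_h}\,\norm{\theta_0}_{H^{-s}}\exp\Big(-C\int_0^tN_r\dd r\Big)
\qquad\text{for all }t\ge0 .
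\]
\end{theorem}

\begin{remark}[Notation]
Constants $c$, $C$, with or without a numerical index, depend only on $d,\beta,c_*,s$. Constants $C_h'$ may also depend on $h$. Finitely many of the latter occur, and $C_h$ in \eqref{eq:N} is chosen larger than all of them. We write $z_m=\hat\theta_t(m)$ and $E_w=E_w(\theta_t)$, and likewise $E'_w$ and $I_w$. For It\^o processes $X,Y$, we denote by $b_X$ the drift of $X$, and by $[X]'$ and $[X,Y]'$ the time derivatives of the brackets.
\end{remark}

\section{Proofs of the main statements}\label{sec:proofs}

\subsection{Evolution of the weighted norms}

\begin{lemma}\label{lem:evolution}
For $w\in\mathcal W_h$, the process $E_w$ is a continuous It\^o process, and
\[
\big|b_{E_w}-\eps^2I_w+2\kappa E'_w\big|\le CN_tE_w,\qquad
[E_w]'\le8\eps^2I_wE_w+CN_tE_w^2 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:evolution}]
The paths of $\theta$ are locally bounded in $L^2$, and $\cP$ maps $H^{-2}$ into $L^2$. So \eqref{eq:ito} and \eqref{eq:fourier} show that $\cP\theta$ is an $L^2$-valued It\^o process. By It\^o's formula,
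\begin{align*}
b_{E_w}={}&-2\kappa E'_w-2\ip{\cP\Lie_u\theta}{\cP\theta}
+\sum_i\Big(\ip{\cP\Lie^2_{\xi_i}\theta}{\cP\theta}+\norm{\cP\Lie_{\xi_i}\theta}_{L^2}^2\Big)\\
&+\eps^2\sum_n\Big(\ip{\cP\Lie^2_{\sigma_n}\theta}{\cP\theta}+\norm{\cP\Lie_{\sigma_n}\theta}_{L^2}^2\Big),\\
[E_w]'={}&4\sum_i\ip{\cP\Lie_{\xi_i}\theta}{\cP\theta}^2+4\eps^2\sum_n\ip{\cP\Lie_{\sigma_n}\theta}{\cP\theta}^2 .
\end{align*}
Now apply Proposition \ref{prop:cancel}.
\end{proof}

\subsection{The lower bound for all times}

\begin{proof}[Proof of Theorem \ref{th:general}]
We construct two weighted norms $X$ and $Y$. The unbounded terms in their equations will all be comparable to a single quantity $\cD$.

\medskip
\noindent\textsl{Step 1: The norm that receives the transfer.}
Let
\[
v(\eta)=(1+h^2|\eta|^2)^{-s},\qquad X=E_v,\qquad S=\sum_j|j|^2v(j),\qquad
\cD=S\eps^2\sum_{m\ne0}|m|^{-2\beta}|z_m|^2 .
\]
Since $2s>d+2$, both $S$ and $\sum_{|j|\le1/h}|j|^2$ are comparable to $h^{-d-2}$. By \eqref{eq:qupper},
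\[
\eps^2I_v\le C_1\cD .
\]

For a lower bound, let $|m|\ge2/h$, and keep in \eqref{eq:q} only the terms for which $j=m+k$ satisfies $|j|\le1/h$. For these terms $v(j)\ge2^{-s}$, $|k|\le3|m|/2$, and
\[
|\Pi_km|^2=\frac{|j|^2|m|^2-(j\cdot m)^2}{|k|^2}.
\]
By the symmetries of the lattice,
\[
\sum_{|j|\le1/h}\big(|j|^2|m|^2-(j\cdot m)^2\big)=\Big(1-\frac1d\Big)|m|^2\sum_{|j|\le1/h}|j|^2 .
\]
Hence $q_v(m)\ge4c_1S|m|^{-2\beta}$ for some $c_1>0$. The modes $|m|<2/h$ contribute at most $C_h'\eps^2X$ to $\cD$, so
\begin{equation}\label{eq:inflow}
\eps^2I_v\ge4c_1\cD-C_h'\eps^2X .
\end{equation}

We turn to the diffusion, assuming $\kappa>0$. Let $b=\big(2h^{-2s}/(c_1S)\big)^{1/(s-\beta-1)}\Theta$. If $\kappa|m|^2>b$, then
\[
2\kappa|m|^2v(m)\le2h^{-2s}\kappa|m|^{2-2s}
\le2h^{-2s}\kappa^{s-\beta}b^{-(s-\beta-1)}|m|^{-2\beta}=c_1S\eps^2|m|^{-2\beta}.
\]
The other modes contribute at most $2bX$ to $2\kappa E'_v$. Therefore
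\begin{equation}\label{eq:diffusion}
2\kappa E'_v\le c_1\cD+C_h'\Theta X,
\end{equation}
and this is trivially true if $\kappa=0$. Lemma \ref{lem:evolution}, \eqref{eq:inflow} and \eqref{eq:diffusion} give
\begin{equation}\label{eq:X}
3c_1\cD-CNX\le b_X\le C_1\cD+CNX,\qquad [X]'\le8C_1\cD X+CNX^2 .
\end{equation}

\medskip
\noindent\textsl{Step 2: The norm that anticipates the transfer.}
Put $A=2^{\beta-1}(12C_1+3c_1)$, $\gamma=h+\kappa h^{-2}$ and $c_2=2c_1/5$. For a number $M\ge1/h$, let
\[
\mu(\eta)=\frac{AS\eps^2}{(M^2+|\eta|^2)^{\beta}\,(\gamma+\kappa|\eta|^2)},\qquad Y=E_\mu .
\]
Then $\mu\in\mathcal W_h$, because $\kappa/\gamma\le h^2$ and $\beta+1\le s$. By \eqref{eq:qupper}, $\gamma\ge h$ and $\eps\le1$,
\[
\eps^2I_\mu\le\frac{CA}{h}\Big(\sum_j\frac{|j|^2}{(M^2+|j|^2)^{\beta}}\Big)\cD .
\]
Since $2\beta>d+2$, the sum tends to zero as $M\to\infty$. We fix $M$, depending on $h$ but not on $\kappa$ or $\eps$, so that
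\[
\eps^2I_\mu\le c_2\cD .
\]

The form of $\mu$ gives the identity
\[
2\kappa E'_\mu=2A\cD_M-2\gamma Y,\qquad
\cD_M:=S\eps^2\sum_{m\ne0}\frac{|z_m|^2}{(M^2+|m|^2)^{\beta}} .
\]
Separating the modes $|m|\le M$, we have $2^{-\beta}\cD-C'_h\eps^2X\le\cD_M\le\cD$. Moreover $\gamma\le N$. Set
\[
R=X+Y .
\]
As $2^{1-\beta}A=12C_1+3c_1$, Lemma \ref{lem:evolution} yields
\begin{equation}\label{eq:Y}
\begin{gathered}
-2A\cD-CNR\le b_Y\le-(12C_1+3c_1-c_2)\cD+CNR,\\
[Y]'\le8c_2\cD Y+CNY^2 .
\end{gathered}
\end{equation}
We also record that
\begin{equation}\label{eq:Rbounds}
\norm{\theta_t}_{H^{-s}}^2\le R_t\le C_h'\norm{\theta_t}_{H^{-\beta}}^2 .
\end{equation}

\medskip
\noindent\textsl{Step 3: A bounded quantity with a large drift.}
Let $\tau=\inf\{t:R_t=0\}$, which is positive. We work on $[0,\tau)$. With $G=\cD/R+N$, the estimates \eqref{eq:X} and \eqref{eq:Y} imply
\begin{equation}\label{eq:crude}
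|b_X|+|b_Y|\le CGR,\qquad [X]'+[Y]'\le CGR^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:logR}
b_{\log R}=\frac{b_X+b_Y}R-\frac{[R]'}{2R^2}\ge-C_2\frac{\cD}R-CN .
\end{equation}
The ratio $\cD/R$ is not bounded uniformly in $\kappa$. To compensate for it, consider $\chi=X/R\in[0,1]$. By It\^o's formula,
\[
b_\chi=\frac{(1-\chi)b_X-\chi\,b_Y}{R}+\frac{-(1-\chi)[X]'+\chi[Y]'+(2\chi-1)[X,Y]'}{R^2}.
\]
Since $|[X,Y]'|\le\frac12([X]'+[Y]')$, the second fraction is at least
\[
-\frac{3[X]'+[Y]'}{2R^2}\ge-(12C_1\chi+4c_2)\frac{\cD}R-CN .
\]
By \eqref{eq:X} and \eqref{eq:Y}, the first fraction is at least
\[
\big(3c_1(1-\chi)+(12C_1+3c_1-c_2)\chi\big)\frac{\cD}R-CN .
\]
Adding the two, and using $3c_1-5c_2=c_1$, we obtain
\begin{equation}\label{eq:chi}
b_\chi\ge c_1\frac{\cD}R-CN .
\end{equation}

\medskip
\noindent\textsl{Step 4: The corrected logarithm.}
Let $K=(C_2+1)/c_1$ and
\[
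V=\log R+K\chi .
\]
The derivatives of $V$ with respect to $X$ and $Y$ are bounded by $(1+K)/R$. So \eqref{eq:crude}, \eqref{eq:logR} and \eqref{eq:chi} give
\[
b_V\ge\frac{\cD}R-C_3N,\qquad [V]'\le C_4\Big(\frac{\cD}R+N\Big).
\]
Put $p_0=2/C_4$ and
\[
U_t=\exp\Big(-p_0V_t-p_0(C_3+1)\int_0^tN_r\dd r\Big).
\]
Then
\[
b_U=p_0U\Big(-b_V+\frac{p_0}2[V]'-(C_3+1)N\Big)\le0 .
\]
Apply the maximal inequality to $U$ stopped when $R$ first falls to $R_0/n$, and let $n\to\infty$. This gives
\[
\mathbb P\Big(\sup_{t<\tau}U_t>\lambda U_0\Big)\le\frac1\lambda\qquad(\lambda>1).
\]
On $\{\tau<\infty\}$ we have $U_t\to\infty$ as $t\uparrow\tau$. Hence $\tau=\infty$ almost surely.

Take $\lambda=\delta^{-2p_0}$ and recall that $0\le\chi\le1$. With probability at least $1-\delta^{2p_0}$,
\begin{equation}\label{eq:Rlower}
R_t\ge\delta^2e^{-K}R_0\exp\Big(-(C_3+1)\int_0^tN_r\dd r\Big)\qquad\text{for all }t\ge0 .
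\end{equation}
Together with \eqref{eq:Rbounds}, this proves the theorem with $p=2p_0$.
\end{proof}

\subsection{The lowest Fourier modes}
We keep the notation above and take $h=1$, so that $X=\norm\theta_{H^{-s}}^2$ and $N\ge1$. Let
\[
F=\sum_{|j|=1}|z_j|^2,\qquad \zeta=F/R\le2^s .
\]

\begin{proposition}\label{prop:low}
Almost surely on $\{\Av(N)<\infty\}$, we have $\limsup_{t\to\infty}\zeta_t>0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Let $|j|=1$. Then $\norm{\Lie_ue_j}_{H^s}\le C|u|_s$, $\norm{\Lie_{\xi_i}e_j}_{H^s}\le C|\xi_i|_s$ and $\norm{\Lie^2_{\xi_i}e_j}_{H^s}\le C|\xi_i|^2_{s+1}$. Testing \eqref{eq:ito} against $e_{-j}$ therefore gives $|b_{z_j}|\le CN\sqrt X$. By \eqref{eq:fourier}, the quantity $J=\sum_{|j|=1}[z_j,\bar z_j]'$ satisfies
\[
c\,\cD\le J\le C\cD+CNX .
\]
For the lower bound, given $m\ne0$, take for $j$ the coordinate vector that minimises $|j\cdot m|$. Then $k=m-j$ satisfies $0<|k|\le2|m|$ and $|\Pi_kj|^2\ge1/8$.

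It follows that $b_F\ge c\cD-CN\sqrt{FR}$ and $[F]'\le4FJ\le CGFR$. Using \eqref{eq:crude} and $\zeta\le C\sqrt\zeta$, we get
\[
b_\zeta=\frac{b_F}R-\zeta\frac{b_R}R-\frac{[F,R]'}{R^2}+\zeta\frac{[R]'}{R^2}
\ge c\frac{\cD}R-C\sqrt\zeta\,G,
\qquad [\zeta]'\le C\zeta G .
\]

Let $\Phi_t=\int_0^t(\cD/R)\dd r$. By \eqref{eq:Rbounds}, $\cD\ge c\eps^2R$, so $\Phi_t\ge c\eps^2t$. On $\{\Av(N)<\infty\}$ this gives $\int_0^tG\dd r=O(\Phi_t)$. Suppose in addition that $\zeta_t\to0$. Then $\int_0^tb_\zeta\dd r\ge(c-o(1))\Phi_t$ and $[\zeta]_t=o(\Phi_t)$. Outside a null set, the martingale part of $\zeta$ is then $o(\Phi_t)$ as well. Hence $\zeta_t\to\infty$, a contradiction.
\end{proof}

\section{The Batchelor scale}\label{sec:batchelor}

\subsection{Arbitrary stirring}
Letting $\delta\to0$ in Theorem \ref{th:general} shows that, almost surely, $\theta_t$ never vanishes and
\begin{equation}\label{eq:asrate}
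\liminf_{t\to\infty}\frac1t\log\norm{\theta_t}_{L^2}\ge
\liminf_{t\to\infty}\frac1t\log\norm{\theta_t}_{H^{-\beta}}\ge-C\Av(N).
\end{equation}
If $\kappa>0$, then \eqref{eq:energy} gives \eqref{eq:length}, and so
\begin{equation}\label{eq:aslength}
\kappa\Av(\ell^{-2})\le C\Av(N)\qquad\text{almost surely.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:uniform}]
Take $h=1$. The hypothesis on $\eps$ means that $\Theta\le1$, so $\Av(N)\le C\mathcal S$. The first bound in \eqref{eq:rates} and the bound on $\ell$ follow from \eqref{eq:asrate} and \eqref{eq:aslength}. For the second bound in \eqref{eq:rates} we may assume $\mathcal S<\infty$. By \eqref{eq:Rlower}, $\liminf t^{-1}\log R_t\ge-C\mathcal S$. By Proposition \ref{prop:low}, $F_t/R_t$ stays away from zero along a sequence of times tending to infinity. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strain}]
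Here $\Theta=\kappa^{2/(2\nu+1)}$. Take $h=\min\{1,\Gamma/(1+\Gamma')\}$, and choose $\kappa_0\le1$ so that
\[
C_h\big(\kappa_0+\kappa_0^{2\nu}+\kappa_0^{2/(2\nu+1)}\big)\le\Gamma .
\]
For $\kappa\le\kappa_0$ we then have $\Av(N)\le3\Gamma$. The constant $C$ in \eqref{eq:aslength} does not depend on $h$, which proves the theorem.
\end{proof}

\subsection{The Kraichnan model}

\begin{proof}[Proof of Theorem \ref{th:kraichnan}]
The last inequality is Theorem \ref{th:uniform} with $s=\beta+2$. For the first we use the two-point function, as in \cite{CDG,Row1,LTZ}.

\medskip
\noindent\textsl{Step 1: The equation for the spectrum.}
Let $y_m=\mathbb E|z_m|^2$ and $g=\sum_my_me_m$. By \eqref{eq:ito} and \eqref{eq:fourier},
\[
\dot y_m=-2\kappa|m|^2y_m+\sum_ka_k^2|\Pi_km|^2(y_{m+k}-y_m).
\]
By \eqref{eq:energy}, $\sum_my_m$ is bounded and $\sum_m|m|^2y_m$ is integrable in time. We may thus multiply by $2y_m$ and sum over $m$. Since $\Pi_k(m+k)=\Pi_km$, this gives
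\[
\frac{\mathrm d}{\mathrm dt}\norm g_{L^2}^2\le-\sum_{m,k}a_k^2|\Pi_km|^2(y_{m+k}-y_m)^2
=-\sum_ka_k^2\int|e_k-1|^2\,|\Pi_k\nabla g|^2 .
\]

\medskip
\noindent\textsl{Step 2: Coercivity.}
Identify $\T^d$ with $[-\pi,\pi]^d$. Given $x$, let $k$ be the coordinate vector that maximises $|k\cdot x|$, and let $l$ be another coordinate vector. Then
\[
c|x|\le|e_k(x)-1|\le|e_l(x)-1|+|e_{k+l}(x)-1| .
\]
So there are two nonparallel vectors $k,k'$, taken from a fixed finite set, with $|e_k(x)-1|\ge c|x|$ and $|e_{k'}(x)-1|\ge c|x|$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\norm g_{L^2}^2\le-c\int|x|^2|\nabla g|^2 .
\]

Let $\bar g$ be the average of $g$ over $[-\pi,\pi]^d\setminus B_1$, and let $\varphi$ be a cutoff supported in $B_2$ and equal to one on $B_1$. Use Poincar\'e's inequality on $[-\pi,\pi]^d\setminus B_1$, and apply Hardy's inequality $\norm f_{L^2}\le\frac2d\norm{|x|\nabla f}_{L^2}$ to $f=\varphi(g-\bar g)$. As $g$ has mean zero, we get
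\[
\norm g_{L^2}\le\norm{g-\bar g}_{L^2}\le C\norm{|x|\nabla g}_{L^2}.
\]
Hence $\norm{g_t}_{L^2}\le e^{-c_0t}\norm{\theta_0}_{L^2}^2$, with $c_0>0$ independent of $\kappa$.

\medskip
\noindent\textsl{Step 3: Decay of the variance.}
Let $\mathcal E=\sum_my_m=\mathbb E\norm\theta_{L^2}^2$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\[
\dot{\mathcal E}\le-2c_0\mathcal E+2c_0\sum_{\kappa|m|^2<c_0}y_m
\le-2c_0\mathcal E+C(\kappa)e^{-c_0t}\norm{\theta_0}_{L^2}^2 .
\]
Thus $\mathcal E(t)\le C(\kappa)e^{-c_0t}\norm{\theta_0}_{L^2}^2$. Use Markov's inequality and the Borel--Cantelli lemma at integer times, and the monotonicity of $\norm{\theta_t}_{L^2}$ in between. This gives $\limsup t^{-1}\log\norm{\theta_t}_{L^2}\le-c_0/2$ almost surely, and \eqref{eq:length} finishes the proof.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

We have proved the Batchelor scale conjecture for the Kraichnan model in the Batchelor regime. We have also shown that the conjectured bound holds for every smooth stirring in the presence of a Kraichnan noise of amplitude $\kappa^\nu$, however large $\nu$ is. The stirring need not be mixing, stationary or Markovian, and it may react to the scalar. In particular, the superexponential decay of \cite{Row2} does not survive any amount of this noise, by Theorem \ref{th:general}.

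The power-law spectrum is used in an essential way. Our theorems make no claim when $\eps=0$, and they do not contain the finite-mode results of \cite{CC,Sta}. We close with some questions.

\begin{itemize}[leftmargin=*]
\item For $d/2<\beta\le d/2+1$, the sum $\sum_ka_k^2|k|^2$ diverges and our proof of \eqref{eq:c3}--\eqref{eq:c4} breaks down. Is the decay rate still bounded uniformly in $\kappa$?
\item Does the conjecture hold for a homogeneous white-in-time flow with an arbitrary smooth spectrum, for instance one that decays exponentially?
\item The constant in Theorem \ref{th:strain} depends on $\nu$. We do not know whether this dependence is necessary.
\end{itemize}

\appendix
\section{The weighted Lie derivative estimates}\label{sec:appendix}

This appendix proves Proposition \ref{prop:cancel}. We first collect the properties of a weight $w\in\mathcal W_h$. Put $\psi=\frac12\log w$ and $[\eta]=(h^{-2}+|\eta|^2)^{1/2}$. For $0\le\lambda\le h^2$ we have $\lambda/(1+\lambda|\eta|^2)\le[\eta]^{-2}$, and also $1+\lambda|\eta|^2\le2(1+\lambda|\eta+k|^2)\jb k^2$. Hence
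\begin{equation}\label{eq:symbol}
|\nabla\psi|\le\frac C{[\eta]},\qquad|\nabla^2\psi|\le\frac C{[\eta]^2},\qquad
e^{\psi(\eta+k)-\psi(\eta)}\le C\jb k^s .
\end{equation}
Moreover, $w$ is radial and nonincreasing, and
\begin{equation}\label{eq:doubling}
w(\eta')\le4^sw(\eta)\qquad\text{if }|\eta'|\ge|\eta|/2 .
\end{equation}

\subsection{Smooth fields}
We follow the double commutator argument of \cite[Appendix A]{AB}, and carry it out in Fourier variables in order to track the constants. In this subsection, $k$ and $l$ run over all of $\Z^d$.

Let $\cQ=\Lie_\xi$. The operators $\cP\cQ$ and $\cP\cQ^2$ are bounded on $L^2$, so we may assume that $f$ is a trigonometric polynomial. Put $g=\cP f$ and $\cT=[\cP,\cQ]\cP^{-1}$, so that $\cP\cQ\cP^{-1}=\cQ+\cT$. Since $\cQ^*=-\cQ$,
\begin{align*}
\ip{\cP\cQ f}{\cP f}&=\ip{\cT g}g,\\
\ip{\cP\cQ^2f}{\cP f}+\norm{\cP\cQ f}_{L^2}^2&=\ip{(\cQ+\cT)g}{(\cT+\cT^*)g}\\
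&=\ip{[\cT,\cQ]g}g+\ip{\cT g}{(\cT+\cT^*)g}.
\end{align*}
Thus \eqref{eq:c1} and \eqref{eq:c2} follow from the operator norm bounds
\begin{equation}\label{eq:opbounds}
\norm\cT\le C\big(\norm{\nabla\xi}_{L^\infty}+h|\xi|_{s+2}\big),\qquad
\norm{[\cT,\cQ]}\le C|\xi|_{s+2}^2 .
\end{equation}

We have
\[
\cT e_m=\ii\sum_kt_k(m)e_{m+k},\qquad
t_k(\eta)=(\hat\xi(k)\cdot\eta)\rho_k(\eta),\qquad
\rho_k(\eta)=e^{\psi(\eta+k)-\psi(\eta)}-1 .
\]
If $|k|\le[\eta]/2$, then $[\,\cdot\,]\ge[\eta]/2$ on the segment from $\eta$ to $\eta+k$, and \eqref{eq:symbol} gives
\begin{equation}\label{eq:rho}
|\rho_k|\le\frac{C|k|}{[\eta]},\qquad
|\nabla\rho_k|\le\frac{C|k|}{[\eta]^2},\qquad
|\rho_k-k\cdot\nabla\psi|\le\frac{C|k|^2}{[\eta]^2}.
\end{equation}
If $|k|>[\eta]/2$, then $|\eta|\le2|k|$, $1\le2h|k|$ and $|\rho_k|\le C\jb k^s$. In both cases,
\begin{equation}\label{eq:rhoall}
|\eta||\rho_k|\le C\jb k^{s+1},\qquad
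|\eta||\rho_k-k\cdot\nabla\psi|\le Ch\jb k^{s+2}.
\end{equation}

An operator of the form $e_m\mapsto c(m)e_{m+k}$ has norm $\sup_m|c(m)|$. By \eqref{eq:rhoall}, replacing $\rho_k$ with $k\cdot\nabla\psi$ therefore changes $\cT$ by an operator of norm at most $Ch|\xi|_{s+2}$. The resulting operator is
\[
e_m\mapsto\sum_{a,b}(\partial_a\xi_b)\,m_b\,\partial_a\psi(m)\,e_m ,
\]
a finite sum of bounded Fourier multipliers followed by multiplications by $\partial_a\xi_b$. Its norm is at most $C\norm{\nabla\xi}_{L^\infty}$. This proves the first bound in \eqref{eq:opbounds}.

For the second, we compute
\[
[\cT,\cQ]e_m=-\sum_{k,l}\Big(\big(t_k(m+l)-t_k(m)\big)\,\hat\xi(l)\cdot m-(\hat\xi(l)\cdot k)\,t_k(m)\Big)e_{m+k+l}.
\]
We claim that each coefficient is at most $C|\hat\xi(k)||\hat\xi(l)|\jb k^{s+2}\jb l$ in modulus. By \eqref{eq:rhoall}, this holds for the second term, and for the first term when $|m|\le3(|k|+|l|)$. Otherwise, every $\eta$ on the segment from $m$ to $m+l$ satisfies $|\eta|\ge\frac23|m|\ge2|k|$. Then \eqref{eq:rho} gives $|\nabla t_k(\eta)|\le C|\hat\xi(k)||k|/|m|$, and the claim follows from the mean value theorem. Summing over $k$ and $l$ completes the proof of \eqref{eq:opbounds}.

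\subsection{The Kraichnan fields}
Write $f_m=\hat f(m)$. By \eqref{eq:fourier}, the sum over $n$ in \eqref{eq:c3} equals
\[
\sum_{m\ne0}|f_m|^2\sum_ka_k^2|\Pi_km|^2\big(w(m+k)-w(m)\big).
\]
Fix $m$. In the range $|k|<|m|/2$ we pair $k$ with $-k$, so that the first order terms cancel. By \eqref{eq:symbol} and \eqref{eq:doubling},
\[
|w(m+k)+w(m-k)-2w(m)|\le C|k|^2|m|^{-2}w(m).
\]
This range thus contributes at most $Cw(m)\sum_ka_k^2|k|^2$ in modulus.

In the range $|k|\ge|m|/2$ we have $|\Pi_km|^2\le4|k|^2$. So the terms containing $w(m)$ obey the same bound. By \eqref{eq:doubling}, so do the terms containing $w(m+k)$ with $|m+k|>|m|/2$. The remaining terms add up to $q_w(m)$, which proves \eqref{eq:c3}.

For \eqref{eq:c4}, note that $\ip{\cP\Lie_{\sigma_n}f}{\cP f}=-\int\sigma_n\cdot f\,\nabla\cP^2f$. We apply \eqref{eq:parseval} and symmetrise, using that $\Pi_kj=-\Pi_km$ when $j+m=k$. This gives
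\[
\sum_n\ip{\cP\Lie_{\sigma_n}f}{\cP f}^2=\frac14\sum_ka_k^2|\Omega_k|^2,\qquad
\Omega_k=\sum_{j+m=k}\big(w(j)-w(m)\big)\,\Pi_kj\,f_jf_m .
\]
The summand is symmetric in $j$ and $m$, and $f_0=0$. So $\Omega_k=\Omega_k'+2\Omega_k''$, where $\Omega'_k$ collects the pairs with $|m|/2<|j|<2|m|$, and $\Omega''_k$ those with $|j|\le|m|/2$.

For the pairs in $\Omega_k'$ we have $\big||j|-|m|\big|\le|k|$. As $w$ is radial, \eqref{eq:symbol} and \eqref{eq:doubling} give
\[
|w(j)-w(m)|\,|\Pi_kj|\le C|k|\sqrt{w(j)w(m)} .
\]
Hence $|\Omega'_k|\le C|k|E_w(f)$.

For the pairs in $\Omega''_k$ we have $0\le w(j)-w(m)\le w(j)$. By the Cauchy--Schwarz inequality,
\[
|\Omega''_k|^2\le E_w(f)\sum_{m:\ |m-k|\le|m|/2}w(m-k)\,|\Pi_km|^2|f_m|^2 .
\]
Multiplying by $a_k^2$ and summing gives $\sum_ka_k^2|\Omega''_k|^2\le E_w(f)I_w(f)$. Since $|\Omega_k|^2\le2|\Omega'_k|^2+8|\Omega''_k|^2$, estimate \eqref{eq:c4} follows. \qed

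\end{document}
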